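\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{proof}{\medbreak\noindent{\it Proof.}\rm}{\hfill$\square$\medbreak}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\mi}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\den}{\operatorname{den}}

\title{Integrability index, multi-circled singularities, and gaps between log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

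\maketitle

\begin{abstract}
We prove that if the log canonical threshold of an ideal of holomorphic germs in $\C^n$ is less than a rational number $p/q$, then it is less by at least $p\,(10^{16}\,q\log\log 16q)^{-2^n}$. Multi-circled singularities show that the exponent $2^n$ is optimal in every dimension. In particular, the gap $\epsilon_n$ below the threshold $1$ satisfies $S_n^{-108}\le\epsilon_n\le S_n^{-1}$, where $S_n=2,6,42,1806,\ldots$ This proves Koll\'ar's conjecture $\epsilon_n=S_n^{-1}$ up to a power independent of $n$.

We also obtain an effective form of the ascending chain condition for thresholds on manifolds, and an explicit order of Taylor expansion that decides whether a hypersurface is log canonical.
\end{abstract}

\section{Introduction and results}

Let $u$ be a plurisubharmonic function near the origin of $\C^n$. The strength of its singularity can be measured by the Lelong number $\nu_u$, by the Lelong numbers $L_k(u)$ of the currents $(dd^cu)^k$ when these are defined, and by the {\it integrability index}
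$$\lambda_u=\inf\{\lambda>0:\: e^{-u/\lambda}\in L^2_{loc}(0)\}.$$
Write $\cO_0$ for the ring of holomorphic germs at $0$ and $\mi$ for its maximal ideal. If $f_1,\ldots,f_N$ generate a nonzero ideal $\cI\subset\mi$ and $u=\max_k\log|f_k|$, then $lc(\cI)=\lambda_u^{-1}$ is a rational number, the {\it log canonical threshold} of $\cI$. For a principal ideal we write $lc(f)$; one has $lc(f)\le1$.

All these quantities can be computed when $u$ is {\it multi-circled}, that is, depends on $|z_1|,\ldots,|z_n|$ only; see Kiselman \cite{Ki} and Rashkovskii \cite{R1}. The computations suggest what to expect in general. Thus it is shown in \cite{R1} that the bounds $\lambda_u\le k^{-1}L_k(u)^{1/k}$ hold first for multi-circled functions and then without symmetry. The optimal bound in terms of all the $L_k$ was found by Demailly and Pham \cite{DP}. It is attained by the functions
\begin{equation}\label{eq:phia}
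\phi_a(z)=\max_k a_k^{-1}\log|z_k|,\qquad a_1\ge\ldots\ge a_n>0;
\end{equation}
see \cite{R2}, \cite{Ba} for results on equality. So multi-circled singularities govern the size of the integrability index. The question studied here is whether they also govern the distribution of its values on ideals.

\medskip

Shokurov \cite{Sh} conjectured that in a fixed dimension there is no strictly increasing sequence of thresholds. In particular, there should be a largest threshold $1-\epsilon_n$ below $1$. Put $S_0=1$ and $S_{k+1}=S_k(S_k+1)$, so that the $S_k+1$ are Sylvester's numbers $2,3,7,43,\ldots$ Then
$$lc(z_1^2+z_2^3+z_3^7+\ldots+z_n^{S_{n-1}+1})=1-S_n^{-1},$$
and a conjecture of Koll\'ar \cite[\S8]{K2} says that this example is extremal:
\begin{equation}\label{eq:kollar}
\epsilon_n=S_n^{-1}.
\end{equation}
It is known for $n\le3$, see \cite{K1}, \cite{K2}.

The existence of $\epsilon_n>0$ was proved by Koll\'ar \cite{K3}, following work of de Fernex and Musta\c t\u a \cite{dFM}. The ascending chain condition was then established by de Fernex, Ein and Musta\c t\u a \cite{dFEM} on manifolds and on local complete intersections, and by Hacon, McKernan and Xu \cite{HMX} in general. These proofs argue by contradiction with infinite sequences of singularities and do not give the size of the gaps. As far as we know, no explicit lower bound for $\epsilon_n$ valid in all dimensions has been available. Doubly exponential bounds are known for the corresponding problems on unit fractions and lattice simplices \cite{Cu}, \cite{He}, \cite{AKN}, which belong to the multi-circled setting.

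\medskip

Our main result, Theorem~\ref{theo:main}, is that for every nonzero ideal $\cI\subset\mi$ and all positive integers $p,q$,
\begin{equation}\label{eq:main}
lc(\cI)<\frac pq\quad\Longrightarrow\quad \frac pq-lc(\cI)\ \ge\ \frac{p}{(10^{16}\,q\log\log 16q)^{2^n}}.
\end{equation}
For all $n$ and $q$ there is a monomial ideal with $0<q^{-1}-lc(\cI)<q^{-2^n}$, so the exponent $2^n$ cannot be lowered. Taking $p=q=1$, we get
\begin{equation}\label{eq:gap}
S_n^{-108}\le\epsilon_n\le S_n^{-1}.
\end{equation}
We do not prove the exact equality (\ref{eq:kollar}), but (\ref{eq:gap}) determines $\log\epsilon_n$ up to an absolute factor. The proof gives an explicit gap below every real number as well, and it does not use the ascending chain condition or the minimal model program.

The model for the argument is the case of $\phi_a$ with integer $a_k^{-1}$, treated in Section~3. There the partial sums $a_1+\ldots+a_j$ approximate the threshold from below and have denominators at most $L_j(\phi_a)$. For a general germ $f$ we take a divisor computing $c=lc(f)$ and define numbers $c=\delta_0>\delta_1>\ldots$ by the vanishing orders of Jacobian minors along it. They replace the tails $a_{j+1}+\ldots+a_n$, and $(\delta_0\cdots\delta_{j-1})^{-1}$ replaces $L_j$. When $\delta_j$ is much smaller than $\delta_{j-1}$, we find a rational number slightly below $c$ whose denominator is controlled by this product.

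This is done in Section~4 for one-parameter families of functions of $j$ variables. The main step is Lemma~\ref{lem:g}, an analogue in higher codimension of Skoda's inequality $\nu_u\le n\lambda_u$ \cite{Sk}. It allows us to replace the function by a polynomial of controlled degree in each variable. The rational number then appears as an exponent of monodromy. Section~5 applies this to arbitrary singularities.

Several ideas are borrowed. The use of a fiber square goes back to Viehweg \cite{Vi}, and the restriction of a multiplier ideal to the diagonal to \cite{DEL}. The link between thresholds and monodromy is due to Varchenko \cite{Va}, and denominators are bounded by Betti numbers as in Fujino and Mori \cite{FM}. The final recursion follows the pattern of \cite{Cu}, \cite{He}.

\section{Integrals over fibers}

Throughout the paper $\tau$ is a distinguished coordinate, and $\ord h$ is the vanishing order of $h$ along $\{\tau=0\}$. The denominator of $\rho\in\Q$ in lowest terms is $\den\rho$, and $\varphi$ is Euler's function.

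The multiplier ideal $\cJ(\fa^t\fb^{t'})$ consists of the $h$ for which $|h|^2|\fa|^{-2t}|\fb|^{-2t'}$ is locally integrable; here $|\fa|$ is the norm of a system of generators. We need two known properties. The first is the restriction theorem, a consequence of the Ohsawa--Takegoshi theorem \cite{DEL}: if $f\not\equiv0$ on a germ of a submanifold $P$, then every element of $\cJ((f|_P)^t)$ extends to an element of $\cJ(f^t)$. The second is the summation formula \cite{Ta}, \cite{JM}: for nonzero ideals on a smooth variety and $t,t'\ge0$,
\begin{equation}\label{eq:sum}
\cJ\big((\fa_1+\fa_2)^t\,\fb^{t'}\big)=\sum_{t_1+t_2=t,\ t_i\ge0}\cJ(\fa_1^{t_1}\fa_2^{t_2}\fb^{t'}).
\end{equation}

\begin{lemma}\label{lem:pull}
Let $H:(\C^N,0)\to(\C^N,0)$ be holomorphic, with Jacobian $J\not\equiv0$. If $\omega\ge0$ is integrable on a neighborhood $U$ of $0$, then $(\omega\circ H)|J|^2$ is integrable on a neighborhood of $0$ depending only on $H$ and $U$. In particular, $h\in\cJ(f_1^{t_1}f_2^{t_2})$ implies
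$$\ord(h\circ H)+\ord J+1>t_1\ord(f_1\circ H)+t_2\ord(f_2\circ H).$$
\end{lemma}

\begin{proof}
On a small closed polydisk the fibers of $H$ have a bounded number of connected components \cite{BM}, and so of isolated points. Apply the change of variables formula, and for the last assertion look at a general point of $\{\tau=0\}$.
\end{proof}

\begin{lemma}\label{lem:straight}
Let $\Psi(y,\tau)$ be a holomorphic germ with values in $\C^k$, and let $D<\infty$ be the least order of the $k\times k$ minors of $\partial\Psi/\partial y$. Near a general point of $\{\tau=0\}$ there are coordinates $(y',y'',\tau)$, with $y''\in\C^k$, in which $\Psi$ is independent of $y'$ and $\det(\partial\Psi/\partial y'')$ is $\tau^D$ times a unit.
\end{lemma}

\begin{proof}
Split the variables so that the minor corresponding to $y''$ has order $D$. Near a general point it is $\tau^D$ times a unit, and it divides the other minors. By Cramer's rule there are holomorphic vector fields $X_l=\partial/\partial y'_l+\sum_i h_{li}\,\partial/\partial y''_i$ annihilating $\Psi$. Their brackets annihilate $\Psi$ and involve only the $\partial/\partial y''_i$, so they vanish. By the Frobenius theorem we can change the coordinates $y''$ so that $X_l=\partial/\partial y'_l$. The ideal generated by the minors is not affected.
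\end{proof}

\begin{lemma}\label{lem:square}
Let $h,f$ be nonzero holomorphic germs in $(z,\tau)\in\C^N\times\C$, $N\ge0$, and let $\omega=|h|^2|f|^{-2t}$ be integrable near $0$. Then $|\tau|^2\omega(z,\tau)\,\omega(\tilde z,\tau)$ is integrable near $0$ in the variables $(z,\tilde z,\tau)$.
\end{lemma}

\begin{proof}
It suffices to show that, on a small polydisk, the direct image of $\omega\,dV$ under $\tau$ has density $O(|\tau|^{-2})$. After a resolution of singularities we deal with finitely many polydisks in which $\tau=w_0^{e_0}\cdots w_N^{e_N}$ with $e_0>0$, and the measure is comparable to $\prod|w_l|^{2\beta_l}dV$ with all $\beta_l>-1$. Fix $w_1,\ldots,w_N\neq0$. Since $|w_0|^{2\beta_0}\le C|w_0|^{-2}$, the direct image of $|w_0|^{2\beta_0}dV(w_0)$ has density at most $C|\tau|^{-2}$. Now integrate in $w_1,\ldots,w_N$.
\end{proof}

A {\it divisorial valuation} of a function field will mean $w=\kappa\ord_E$, where $\kappa\in\Q$ is positive and $E$ is a prime divisor on a smooth model. For a nonzero rational form $\Theta$ of top degree, put
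$$A_\Theta(w)=\kappa\,(1+\ord_E\Theta).$$
Suppose that $w$ has a center on a smooth model, and that the poles of $\Theta$ lie on a simple normal crossing divisor $\sum E_l$ of this model. Then
\begin{equation}\label{eq:snc}
A_\Theta(w)\ge\sum_l w(E_l)\,A_\Theta(\ord_{E_l}).
\end{equation}
Equality holds if $w$ is monomial with respect to $\sum E_l$ and the zeros of $\Theta$ also lie on this divisor.

The next lemma is a version of classical results \cite{Va}, \cite{Bar}.

\begin{lemma}\label{lem:mon}
Let $\cZ$ be an irreducible variety, smooth and projective of relative dimension $d$ over a Zariski open subset of the plane with coordinates $(\eta,\xi)$. Let $\Theta\neq0$ be a regular form of top degree on $\cZ$. Denote by $\beta_0$ the infimum of $A_\Theta(w)$ over the divisorial valuations whose restriction to $\C(\eta,\xi)$ is the order of vanishing along $\{\eta=0\}$. Then $\beta_0\in\Q$, and $\varphi(\den\beta_0)$ is at most the $d$-th Betti number of a fiber.
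\end{lemma}

\begin{proof}
Extend $\cZ$ to a smooth variety, projective over the plane, on which $\{\eta=0\}$ has simple normal crossing support. Over a general point of the line $\{\eta=0\}$ the poles of $\Theta$ lie on this divisor. By (\ref{eq:snc}), $\beta_0$ is the minimum of $A_\Theta(\ord_E)/\ord_E\eta$ over its components $E$ that dominate the line.

Fix a general value of $\xi$, and write $\Theta=\sigma_\eta\wedge d\eta/\eta\wedge d\xi$. For small $\eta\ne0$, $\sigma_\eta$ is a holomorphic $d$-form on the fiber $Z_\eta$. Let $I(\eta)=i^{d^2}\int_{Z_\eta}\sigma_\eta\wedge\bar\sigma_\eta$. By Fubini's theorem, $I(\eta)|\eta|^{-2t-2}$ is integrable near $0$ exactly when $t<\beta_0$.

By the regularity and monodromy theorems \cite{De}, \cite{Sch}, the cohomology class of $\sigma_\eta$ has, in a multivalued flat frame, a convergent expansion $\sum\sigma_{\beta,l}\,\eta^\beta(\log\eta)^l$. Here $l$ is bounded, the $\beta$ are rational and bounded below, and each $e^{2\pi i\beta}$ is an eigenvalue of the monodromy. The intersection form is flat, so with $\theta=\arg\eta$,
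$$I(\eta)=\sum_{\beta,\beta'}|\eta|^{\beta+\beta'}e^{i(\beta-\beta')\theta}P_{\beta\beta'}(\log|\eta|,\theta)$$
for some polynomials $P_{\beta\beta'}$. As $I$ is single-valued and such an expansion is unique, the polynomials do not depend on $\theta$. The mean value of $I$ over a circle is therefore $\sum_\beta|\eta|^{2\beta}P_{\beta\beta}(\log|\eta|)$, and $\beta_0$ is the least $\beta$ with $P_{\beta\beta}\ne0$.

Thus $e^{2\pi i\beta_0}$ is an eigenvalue of an automorphism of $H^d(Z_\eta,\Q)$. Its degree over $\Q$ is $\varphi(\den\beta_0)$.
\end{proof}

\section{Multi-circled singularities}

For the function (\ref{eq:phia}) one has $\lambda_{\phi_a}^{-1}=\sum a_k$ and $L_j(\phi_a)=(a_1\cdots a_j)^{-1}$, see \cite{R1}. Let $a_k=1/m_k$ with integers $m_k$, so that $c=\sum a_k$ is the threshold of the ideal $(z_1^{m_1},\ldots,z_n^{m_n})$. Put $\delta_j=a_{j+1}+\ldots+a_n$. The number $c-\delta_j$ has denominator at most $L_j(\phi_a)$, so $c<1/q$ implies
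\begin{equation}\label{eq:model}
\Big(\frac1q-c\Big)+\delta_j\ge\frac1{q\,L_j(\phi_a)},\qquad 0\le j\le n,
\end{equation}
where $L_0=1$. Also $L_{j+1}/L_j\le(n-j)/\delta_j$. Hence, as long as $\delta_j\ge q^{-1}-c$, the number $qL_j$ is at most squared at each step, up to a factor $2(n-j)$. The squaring does occur.

\begin{proposition}\label{prop:sharp}
Let $q_0=q$, $q_{k+1}=q_k(q_k+1)$ and $m_k=q_{k-1}+1$. The ideal $(z_1^{m_1},\ldots,z_n^{m_n})$ and the function $\sum z_k^{m_k}$ both have threshold $q^{-1}-q_n^{-1}$, and $q_n>q^{2^n}$.
\end{proposition}

\begin{proof}
We have $m_k^{-1}=q_{k-1}^{-1}-q_k^{-1}$ and $q_{k+1}>q_k^2$. A general linear combination $f$ of generators of an ideal $\cI\subset\mi$ satisfies
\begin{equation}\label{eq:general}
lc(f)=\min\{1,lc(\cI)\},
\end{equation}
see \cite[\S9.2]{La}. In our case the coefficients can be absorbed in the variables.
\end{proof}

For $q=1$ this gives $q_n=S_n$ and the upper bound in (\ref{eq:gap}). The rest of the paper is devoted to a substitute for (\ref{eq:model}) in the absence of symmetry.

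\section{One-parameter families}

Fix integers $j\ge1$, $b\ge0$, $m\ge1$ and a number $c\in(0,1)$, and put
$$K=2(2j)^j,\qquad s=2b+2,\qquad r=2s.$$
Let $f(z,\tau)$ and $\Phi(y,\tau)$ be holomorphic germs at the origin of $\C^j\times\C$, with values in $\C$ and $\C^j$ respectively, and let $\Phi(0,\tau)=0$. We set
$$v(h)=\ord h(\Phi(y,\tau),\tau).$$
In this section we assume that there are integers $D_1\ge\ldots\ge D_j\ge5K(b+1)$ such that
\begin{itemize}
\item[(a)] $|f|^{-2c'}|\tau|^{2b'-2}$ is integrable near $0$ whenever $0<c'<c$ and $b'>b$;
\item[(b)] $v(f)=m$ and $\ord\det(\partial\Phi/\partial y)=D_1=cm-b$;
\item[(c)] all minors of $\partial\Phi/\partial y$ of size $j-i+1$ have order at least $D_i$, for $1\le i\le j$.
\end{itemize}
These conditions are invariant under linear changes of $z$. By (c) with $i=j$ we have $v(z_l)\ge D_j>r$, so $v$ is positive on the variables
$$\zeta=z/\tau^r.$$
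The Jacobian of the map $(y,\tau)\mapsto(\zeta,\tau)$ has order $\alpha m$, where
\begin{equation}\label{eq:alpha}
\alpha=\frac{D_1-jr}{m}=c-\frac{b+jr}{m}>0.
\end{equation}
Our goal is to find a rational number in $[\alpha,c]$ with controlled denominator.

\subsection{Equations of bounded degree}

\begin{lemma}\label{lem:g}
Let $1\le i\le j$. For almost every linear subspace $\Sigma\subset\C^j$ of dimension $i-1$ there is a polynomial $g(\zeta,\tau)$, invariant under translations of $\zeta$ by $\Sigma$, such that
$$v(g)\ge D_i/2,\qquad 1\le\deg g(\cdot,0)\le K.$$
\end{lemma}

\begin{proof}
Put $k=j-i+1$ and write $z=(z',z'')\in\C^{i-1}\times\C^k$. Fix $c'\in(0,c)$ with $2(c-c')m\le1$. By (a), $\omega=|f|^{-2c'}|\tau|^{2b}$ is integrable near $0$.

We first choose a slice. In a chart of the Grassmannian, $\Sigma=\{z''=Tz'\}$ with a matrix $T$. For fixed $(z',\tau)\ne0$ consider the linear map $(T,\theta)\mapsto Tz'+\theta\tau^r$, where $\theta\in\C^k$. It sends the Lebesgue measure of a given ball to a measure with density $O((|z'|^2+|\tau|^{2r})^{-k})$. By Fubini's theorem, for almost all $(T,\theta)$ the function
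$$(|z'|^2+|\tau|^{2r})^k\,\omega(z',Tz'+\theta\tau^r,\tau)$$
is integrable near $0$. Fix such a pair, and make a linear change of $z$ so that $T=0$.

Let $\psi$ be one of the functions $z_1^k,\ldots,z_{i-1}^k,\tau^{rk}$. On the fiber square, with coordinates $(z',\tilde z',z'',\tau)$, consider
$$f_2=f(z',z'',\tau)\,f(\tilde z',z'',\tau).$$
Apply Lemma~\ref{lem:square} with $h=\tau^b\psi$. It shows that $\tau^{2b+1}\psi(z',\tau)\psi(\tilde z',\tau)$ lies in the multiplier ideal, with exponent $c'$, of the restriction of $f_2$ to $\{z''=\theta\tau^r\}$. By the restriction theorem it extends to a germ $h_2\in\cJ(f_2^{c'})$. Put $h(z,\tau)=h_2(z',z',z'',\tau)$. Then
\begin{equation}\label{eq:cong}
h\equiv\tau^{2b+1}\psi^2\pmod{z''-\theta\tau^r}.
\end{equation}

Next we estimate $v(h)$. Write $\Phi=(\Phi',\Phi'')$ and apply Lemma~\ref{lem:straight} to $\Phi''$. In the new coordinates, $\det(\partial\Phi''/\partial y'')$ has an order $D\ge D_i$, and so $\det(\partial\Phi'/\partial y')$ has order $D_1-D$. The map
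$$H(y',\tilde y',y'',\tau)=\big(\Phi'(y',y'',\tau),\,\Phi'(\tilde y',y'',\tau),\,\Phi''(y'',\tau),\,\tau\big)$$
sends $\{\tau=0\}$ to the origin. Its Jacobian has order $2D_1-D$, and $\ord(f_2\circ H)=2m$. By Lemma~\ref{lem:pull} and (b),
$$\ord(h_2\circ H)+2D_1-D+1>2c'm\ge2D_1+2b-1.$$
Setting $\tilde y'=y'$ can only raise the order. Hence
\begin{equation}\label{eq:vh}
v(h)\ge D_i+2b-1.
\end{equation}

It remains to eliminate $z'$. Substitute $z''=\tau^sx$, so that $z''-\theta\tau^r=\tau^{2b+2}(x-\theta\tau^s)$. By (\ref{eq:cong}) and (\ref{eq:vh}), the germ $h_\psi=\tau^{-2b-1}h$ satisfies
$$h_\psi=\psi^2+\tau\sum_l(x_l-\theta_l\tau^s)\,h_{\psi,l}(z',x,\tau),\qquad v(h_\psi)\ge D_i-2.$$
Since $v$ is positive on all the variables $z',x,\tau$, we may replace the $h_{\psi,l}$ by Taylor polynomials of high degree.

Let $\fb\subset\C[z',x,\tau]$ be generated by all the $h_\psi$ and by $\tau^{D_i+2rk}$. Then $v\ge D_i-2$ on $\fb$. In $B=\C[z',x,\tau]/\fb$ the variables $z'$ are nilpotent, so $B$ is a finite $\C[x,\tau]$-module. Its zeroth Fitting ideal annihilates $B$ and hence lies in $\fb$. Fitting ideals commute with base change, and the substitution $x=\theta\tau^s$ turns $B$ into
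$$\C[z',\tau]/(z_1^{2k},\ldots,z_{i-1}^{2k},\tau^{2rk}).$$
The Fitting ideal of this $\C[\tau]$-module is generated by $\tau^{e_0}$, where $e_0=2s(2k)^i\le sK$. So there is $\tilde g\in\fb\cap\C[x,\tau]$ with $\tilde g(\theta\tau^s,\tau)=\tau^{e_0}$.

We have $x=\tau^s\zeta''$. Write $\tilde g(\tau^s\zeta'',\tau)=\tau^eg(\zeta'',\tau)$ with $g(\cdot,0)\neq0$. Then $e\le e_0\le sK$. A monomial $x^\beta\tau^l$ contributes to $g(\cdot,0)$ only if $s|\beta|+l=e$, so $\deg g(\cdot,0)\le K$. Finally,
$$v(g)\ge D_i-2-sK\ge D_i/2,$$
because $D_i\ge5K(b+1)$ and $K\ge4$. In particular $g(0,0)=0$, so $g(\cdot,0)$ is not constant.
\end{proof}

\subsection{Reduction to a polynomial}

Let $\Theta=d\zeta_1\wedge\ldots\wedge d\zeta_j\wedge d\tau/\tau$.

\begin{lemma}\label{lem:F}
After a linear change of $\zeta$, there are integers $N_i$ with $2/c\le N_i\le3Km/D_i$ and a polynomial $F(\zeta,\tau)$, of degree $N_i$ in $\zeta_i$, such that
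\begin{itemize}
\item[{\rm(i)}] $v(F)\ge m$;
\item[{\rm(ii)}] $A_\Theta(w)\ge c\,w(F)-(c-\alpha)m$ for every divisorial valuation $w$ of $\C(\zeta,\tau)$ with $w(\tau)=1$;
\item[{\rm(iii)}] for general $(x,\tau)\in\C^2$, the closure of $\{F(\cdot,\tau)=x\}$ in $(\PP^1)^j$ is a smooth hypersurface of multidegree $(N_1,\ldots,N_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
Almost every complete flag $\Sigma_0\subset\ldots\subset\Sigma_j$ is such that Lemma~\ref{lem:g} applies to $\Sigma_0,\ldots,\Sigma_{j-1}$. We choose a flag step by step, so that at each stage almost all its completions have this property. By Fubini's theorem, this excludes only a null set at each step. Once $\Sigma_{i-1}$ is chosen, let $g_i$ be the polynomial given by the lemma. We require also that the top homogeneous part of $g_i(\cdot,0)$ does not vanish on the line $\Sigma_i/\Sigma_{i-1}$. In coordinates adapted to the flag, $g_i(\cdot,0)$ depends only on $\zeta_i,\ldots,\zeta_j$ and, after multiplication by a constant, is monic in $\zeta_i$.

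Put $G_i=g_i^{\lceil2m/D_i\rceil}$ and let $N_i$ be the degree of $G_i(\cdot,0)$ in $\zeta_i$. Then $v(G_i)\ge m$. The bounds on $N_i$ follow from $D_i\le cm$.

The function $f(\tau^r\zeta,\tau)$ is a power series in $\tau$ whose coefficients are polynomials in $\zeta$. Let $f_0$ be its truncation modulo $\tau^m$, and set
$$\fc=(f_0,G_1,\ldots,G_j,\tau^m)\subset\C[\zeta,\tau].$$
Then $v\ge m$ on $\fc$. Let $W$ be the space of elements of $\fc$ of degree at most $N_i$ in each $\zeta_i$ and at most $m$ in $\tau$. We will take for $F$ a general element of $W$, so (i) holds.

We claim that $W$ generates $\fc$. Let $W_0$ be the space of all polynomials of degree less than $N_i$ in each $\zeta_i$ and less than $m$ in $\tau$. Successive division by $G_1(\cdot,0),\ldots,G_j(\cdot,0)$, and induction on the power of $\tau$, give
\begin{equation}\label{eq:div}
\C[\zeta,\tau]=W_0+(G_1,\ldots,G_j,\tau^m).
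\end{equation}
Subtract from $G_i$ multiples of $G_{i+1},\ldots,G_j$ so that its value at $\tau=0$ has degree less than $N_l$ in $\zeta_l$ for $l>i$. Then reduce its part divisible by $\tau$ to an element of $\tau W_0$ by (\ref{eq:div}). This produces $\tilde G_i\in W$ whose values at $\tau=0$ again form a triangular monic system of degrees $N_i$. So (\ref{eq:div}) holds with $\tilde G_i$ in place of $G_i$. As $\tau^m\in W$ and $\fc\cap W_0\subset W$, the claim follows.

Regard $W$ as a space of sections of $\cO(N_1,\ldots,N_j)$ on $P=(\PP^1)^j\times\C$, and let $H_i=\{\zeta_i=\infty\}$. The sections given by $W_0$ vanish on every $H_i$. By (\ref{eq:div}), each monomial $\zeta^\beta$ with $\beta_i\le N_i$ lies in $W+W_0$. Hence $W$ has no base points on $\bigcup H_i$. Its base ideal is thus $\fc$, whose zero set is a finite subset of $\C^j\times\{0\}$. By Bertini's theorem, (iii) holds for $(x,\tau)=(0,1)$, and so for general $(x,\tau)$.

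Let $A(w)$ be the usual log discrepancy of $w$ over $P$, and put $b_1=b+jr=(c-\alpha)m$. Near each zero of $\fc$ we have $|f(\tau^r\zeta,\tau)|\le C|\fc|$. By (a), the function $|\fc|^{-2c'}|\tau|^{2b'-2}$ is integrable there for all $c'<c$ and $b'>b_1$. Therefore
$$A(w)+(b_1-1)\,w(\tau)\ge c\,w(\fc)$$
for all divisorial $w$ centered on $P$; this is trivial if $w(\fc)=0$. On a log resolution of $\tau\fc$, the zero divisor $Z_F$ of the section $F$ pulls back to the divisor of $\fc$ plus a smooth divisor meeting the others transversally. Since $c<1$, the last inequality remains true with $w(Z_F)$ in place of $w(\fc)$. Finally,
$$A_\Theta(w)=A(w)-w(\tau)-2\sum w(H_i),\qquad w(F)=w(Z_F)-\sum N_iw(H_i).$$
As $cN_i\ge2$, this gives (ii).
\end{proof}

\subsection{Sublevel sets}

For $t>0$ put
$$V(t)=\inf\{A_\Theta(w):\: w(\tau)=1,\ w(F)\ge t\},$$
where $w$ runs over the divisorial valuations of $\C(\zeta,\tau)$. This is the valuative counterpart of the rate at which the volume of $\{\zeta:|F(\zeta,\tau)|<|\tau|^t\}$ tends to zero.

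\begin{lemma}\label{lem:V}
For all rational $t\in(0,m)$,
$$ct-(c-\alpha)m\le V(t)\le\alpha t.$$
\end{lemma}

\begin{proof}
The first inequality follows from Lemma~\ref{lem:F}(ii). Suppose that $V(t)>\alpha t$. Choose a positive integer $l$ such that $lt$ is an integer, and let $\fa=(F^l,\tau^{lt})\subset\C[\zeta,\tau]$. We claim that for large $\kappa$ and any integer $e\ge\kappa t$,
\begin{equation}\label{eq:member}
\tau^e\in\cJ\big(\fa^{\kappa/l}\,\tau^{e+1+\alpha t-\kappa t}\big).
\end{equation}
This has to be checked along the prime divisors of a log resolution of $\tau\fa$. There is no condition along a divisor on which $\tau$ does not vanish. For each of the finitely many others, normalize its valuation $w$ by $w(\tau)=1$. The condition is then
$$A_\Theta(w)>\alpha t-\kappa\max\{0,\,t-w(F)\}.$$
If $w(F)\ge t$ it holds by our assumption, and otherwise it holds for large $\kappa$.

By (\ref{eq:member}) and the summation formula (\ref{eq:sum}), $\tau^e$ is a finite sum of polynomials
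$$h_\mu\in\cJ\big(F^\mu\,\tau^{e+1+t(\alpha-\mu)}\big),\qquad 0\le\mu\le\kappa.$$
If $\mu\le\alpha$, then $h_\mu$ is divisible by $\tau^{e+1}$. If $\mu>\alpha$, we apply Lemma~\ref{lem:pull} to the map $(y,\tau)\mapsto(\zeta,\tau)$ and get
$$v(h_\mu)+\alpha m+1>\mu m+e+1+t(\alpha-\mu),$$
that is, $v(h_\mu)>e+(\mu-\alpha)(m-t)>e$. So $v(h_\mu)>e$ for every $\mu$, which contradicts $v(\tau^e)=e$.
\end{proof}

\subsection{Denominators}

\begin{proposition}\label{prop:family}
Under assumptions {\rm(a)--(c)}, there is $\rho\in\Q$ such that
$$c-\frac{5j(b+1)}m\le\rho\le c,\qquad \varphi(\den\rho)\le4\,j!\,(3K)^j\prod_{i=1}^j\frac m{D_i}.$$
\end{proposition}

\begin{proof}
Take a smooth projective modification of $P=(\PP^1)^j\times\C$ on which the divisors of $F$, $\tau$ and $\Theta$ are supported on a simple normal crossing divisor $\sum E_l$. Every $w$ with $w(\tau)=1$ has a center on it, and $w(F)$, $w(\tau)$ are linear in the numbers $w(E_l)$. By (\ref{eq:snc}), $V(t)$ can be computed using monomial valuations only. It is thus the least of the values of finitely many rational linear programs with parameter $t$.

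Consequently $V(t)=\rho t-\mu$ on some interval $(t_0,m)$, with $\rho,\mu\in\Q$, and for rational $t$ the infimum is attained at a monomial divisorial valuation. The two bounds in Lemma~\ref{lem:V} agree at $t=m$, so
$$\alpha\le\rho\le c.$$
By (\ref{eq:alpha}) this gives the first assertion, and $\rho>0$.

Shrink the interval so that it contains none of the ratios $\ord_{E_l}F/\ord_{E_l}\tau$. Let $Q\ge2$ be a common denominator of $\rho$ and $\mu$. Choose $t=p_1/p_2\in(t_0,m)$, where $p_2$ is a high power of $Q$ and $p_1\equiv1\pmod Q$. Then $p_1,p_2$ are coprime. Take integers with $e_1p_1+e_2p_2=1$ and put
$$\eta=F^{e_1}\tau^{e_2},\qquad\xi=F^{p_2}\tau^{-p_1},$$
so that $F=\eta^{p_1}\xi^{e_2}$ and $\tau=\eta^{p_2}\xi^{-e_1}$.

Let $w$ be a monomial valuation realizing $V(t)$. Since $V$ is strictly increasing near $t$, we have $w(F)=t$. So $w(\xi)=0$ and $w(\eta)=1/p_2$. At the center of $w$, the function $\xi$ is a unit times a Laurent monomial in the equations of the $E_l$. This monomial is not trivial: by the choice of $t$, it has a nonzero exponent at each $E_l$ on which $\tau$ vanishes. Distinct powers of $\xi$ therefore cannot cancel, and $w$ is trivial on $\C(\xi)$. Hence $p_2w$ restricts on $\C(\eta,\xi)$ to the order of vanishing along $\{\eta=0\}$. Conversely, any valuation with this restriction takes the values $p_1$ on $F$ and $p_2$ on $\tau$.

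Let $\cZ$ be the family of the hypersurfaces in Lemma~\ref{lem:F}(iii) over a sufficiently small Zariski open subset of $\{x\tau\ne0\}$. Its function field is $\C(\zeta,\tau)$, with $x=F$. Since $N_i\ge2$, the form $d\zeta_1\wedge\ldots\wedge d\zeta_j/(F-x)$ has no poles along the $H_i$. Up to sign, $\Theta$ is the product of its Poincar\'e residue with $dx\wedge d\tau/\tau$, so $\Theta$ is regular on $\cZ$. Lemma~\ref{lem:mon} applies with
$$\beta_0=p_2V(t)=\rho p_1-\mu p_2\equiv\rho\pmod{\mathbb Z}.$$
It shows that $\varphi(\den\rho)$ is at most the middle Betti number of a smooth hypersurface $Z\subset(\PP^1)^j$ of multidegree $(N_1,\ldots,N_j)$.

The Chern class formula gives
$$\chi(Z)=\sum_{\emptyset\ne I\subset\{1,\ldots,j\}}(-1)^{|I|-1}\,|I|!\ 2^{j-|I|}\prod_{i\in I}N_i,$$
so $|\chi(Z)|\le3\,j!\prod N_i$. By the Lefschetz theorem and Poincar\'e duality, the other Betti numbers of $Z$ add up to at most $2^j\le\prod N_i$. The middle one is thus at most $4\,j!\prod N_i$, and $N_i\le3Km/D_i$.
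\end{proof}

\section{Gaps for the integrability index: general case}

We start with the substitute for the partial sums of Section~3. Put
$$M_j=(10j)^{2j^2},\qquad j\ge1.$$
With $K=2(2j)^j$ as before, we have $M_j\ge4\,j!\,(6K)^j\ge11K$. Note that $M_j$ does not depend on the dimension $n$.

\begin{theorem}\label{theo:structure}
Let $f\in\mi$ be a nonzero germ in $\C^n$ with $c=lc(f)<1$. Then there are numbers
$$c=\delta_0>\delta_1>\ldots>\delta_{n'}=0,\qquad n'\le n,$$
such that for each $j=1,\ldots,n'$ at least one of the following holds:
\begin{itemize}
\item[{\rm(A)}] $\delta_j>\delta_{j-1}/M_j$;
\item[{\rm(B)}] there is a rational $\rho\in[c-10j\delta_j,\,c]$ with $\varphi(\den\rho)\le M_j/(\delta_0\cdots\delta_{j-1})$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\pi:Y\to U$ be a log resolution of $f$ over a neighborhood of $0$. We take $U$ so small that $|f|^{-2c'}$ is integrable on $U$ for all $c'<c$. Let $E\subset Y$ be a prime divisor computing $c$.

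We may assume that $\pi(E)$ is a point. Indeed, if $\pi|_E$ has generic rank $d>0$, choose a linear projection $\C^n\to\C^d$ whose composition with $\pi|_E$ has the same rank. By Sard's theorem it has a fiber $\Sigma$ such that $\pi^{-1}(\Sigma)$ is smooth, meets $E$, and is transversal to all strata of the resolution. This gives a log resolution of $f|_\Sigma$ with the same numerical data, and a component of $E\cap\pi^{-1}(\Sigma)$ is mapped to a point. The threshold of $f|_\Sigma$ at that point is $c$. So we assume $\pi(E)=\{0\}$ and take $n'=n$.

Let $m=\ord_Ef$, and let $(\tau,y)$ be local coordinates at a general point of $E=\{\tau=0\}$. Consider the logarithmic Jacobian matrix of $z=\pi(\tau,y)$,
\begin{equation}\label{eq:logjac}
\Big(\tau\frac{\partial z}{\partial\tau},\ \frac{\partial z}{\partial y_1},\ \ldots,\ \frac{\partial z}{\partial y_{n-1}}\Big).
\end{equation}
Let $d_j$ be the least order of its minors of size $n-j$, with $d_n=0$, and set $\delta_j=d_j/m$. These numbers do not depend on the coordinates $(\tau,y)$. The integer $d_0$ is the log discrepancy of $E$, so $\delta_0=c$. All entries of (\ref{eq:logjac}) vanish on $E$, so $d_{j-1}>d_j$.

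Suppose first that $j<n$ and that (A) fails. Then $d_j\ge1$ and $d_{j-1}\ge11Kd_j$. Renumber the variables so that $d_j$ is attained on the rows $z''=(z_{j+1},\ldots,z_n)$, and write $z=(z',z'')$. At a general point of $E$ we can choose $\tau$ so that $z_n$ is a power of $\tau$. Apply Lemma~\ref{lem:straight} to $(z_{j+1},\ldots,z_{n-1})$. We get coordinates $y=(y',y'')\in\C^j\times\C^{n-j-1}$ in which $z''=\Psi(y'',\tau)$, and the Jacobian of $\Psi$ with respect to $(y'',\tau)$ is $\tau^{d_j-1}$ times a unit.

The matrix (\ref{eq:logjac}) is now block triangular. Put $D_i=d_{i-1}-d_j$ for $1\le i\le j$. Then the minors of $\partial z'/\partial y'$ of size $j-i+1$ have order at least $D_i$. Moreover, $\det(\partial z'/\partial y')$ and $f\circ\pi$ are units times $\tau^{D_1}$ and $\tau^m$, respectively.

By Lemma~\ref{lem:pull}, the functions
$$|f(z',\Psi(y'',\tau))|^{-2c'}|\tau|^{2d_j-2},\qquad c'<c,$$
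are integrable on a fixed neighborhood of $0$ in the variables $(z',y'',\tau)$. By Fubini's theorem, applied to a sequence $c'\to c$, we can fix a small $y''$ for which all of them are integrable in $(z',\tau)$. Put $\gamma(\tau)=z'(\tau,0,y'')$. The germs
$$f(z'+\gamma(\tau),\Psi(y'',\tau)),\qquad\Phi(y',\tau)=z'(\tau,y',y'')-\gamma(\tau)$$
satisfy (a)--(c) with $b=d_j$, and $D_j\ge10Kd_j\ge5K(b+1)$. Since $b+1\le2d_j$ and $D_i\ge d_{i-1}/2$, Proposition~\ref{prop:family} gives (B).

Now let $j=n$. For a large integer $N$ put $\gamma(\tau)=\pi(\tau^N,0)$, and consider
$$f(z+\gamma(\tau)),\qquad\Phi(y_0,y,\tau)=\pi\big(\tau^N(1+y_0),y\big)-\gamma(\tau).$$
These satisfy (a)--(c) with $b=0$, $D_i=Nd_{i-1}$, and $Nm$ in place of $m$. Proposition~\ref{prop:family} gives rational numbers that tend to $c$ as $N\to\infty$ and whose denominators obey the bound in (B). That bound allows only finitely many denominators, so it holds for $\rho=c$.
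\end{proof}

Denote $\ell(x)=\log\log16x$, so that $\ell(x)\ge1$ for $x\ge1$, and put
$$\varepsilon(n,q)=\big(10^{16}\,q\,\ell(q)\big)^{-2^n}.$$

\begin{theorem}\label{theo:main}
Let $\cI\subset\mi$ be a nonzero ideal of germs in $\C^n$, and let $p,q$ be positive integers. If $lc(\cI)<p/q$, then
$$lc(\cI)\le\frac pq-p\,\varepsilon(n,q).$$
\end{theorem}

\begin{proof}
By (\ref{eq:general}), a general linear combination $f$ of generators of $\cI^p$ has threshold $c=lc(\cI)/p<1/q$. We have to show that $\epsilon=q^{-1}-c$ is at least $\varepsilon(n,q)$. Let $\delta_j$ be given by Theorem~\ref{theo:structure}, and put
$$x_j=\frac q{\delta_0\cdots\delta_{j-1}},\qquad\Lambda=\ell(q),\qquad T_j=10^{\,1+2(j^2+1)(j+2)/3}.$$
The sequence $T_j$ is increasing and $T_0\ge2$. For $j\ge1$ we have $T_j\ge385j^2M_j$, because $\log_{10}(10j)\le(j+2)/3$. The sums $\sum_{j\ge0}2^{-j-1}j^k$ equal $1,1,3,13$ for $k=0,1,2,3$, so
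\begin{equation}\label{eq:T}
\sum_{j\ge0}2^{-j-1}\log_{10}T_j=1+\frac{44}3<16.
\end{equation}

Suppose that $\epsilon<\varepsilon(n,q)$. We show by induction that for all $j\le n'$,
\begin{equation}\label{eq:ind}
\delta_j\ge(T_jx_j\Lambda)^{-1}.
\end{equation}
This will contradict $\delta_{n'}=0$.

Let (\ref{eq:ind}) hold for all indices $i<j$. Then $x_{i+1}\Lambda\le T_i(x_i\Lambda)^2$ for these $i$, and $x_0=q$. Since $2^{-j}\log T_j\le\sum_{i\ge j}2^{-i-1}\log T_i$, relation (\ref{eq:T}) gives
\begin{equation}\label{eq:size}
T_jx_j\Lambda\le(10^{16}q\Lambda)^{2^j}.
\end{equation}
In particular $\epsilon<(T_jx_j\Lambda)^{-1}$, so it is enough to prove
\begin{equation}\label{eq:max}
\max\{\epsilon,\delta_j\}\ge(T_jx_j\Lambda)^{-1}.
\end{equation}
For $j=0$ this follows from $\epsilon+\delta_0=1/q$. In case (A) it follows from $\delta_{j-1}\ge1/x_j$.

Consider case (B). We use the standard estimates $Q\le2\varphi(Q)^2$ and, for $Q\ge16$, $Q/\varphi(Q)\le2\log\log Q+3$, see \cite{RS}. They show that $\varphi(Q)\le B$ implies $Q\le7B\,\ell(B)$. By (\ref{eq:size}), $16M_jx_j\le(16q)^{14\cdot2^j}$, whence
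$$\ell(M_jx_j)\le\log14+j\log2+\Lambda\le5j\Lambda.$$
Thus $q\den\rho\le35jM_jx_j\Lambda$. Since $\rho\le c<1/q$, we get
$$\epsilon+10j\delta_j\ge\frac1q-\rho\ge\frac1{q\den\rho}\ge\frac1{35jM_jx_j\Lambda},$$
and (\ref{eq:max}) follows.
\end{proof}

In terms of the integrability index, the theorem says that for $u=\log|\cI|$ and a positive integer $q$, the inequality $\lambda_u>q$ implies $\lambda_u\ge q+q^2\varepsilon(n,q)$.

\begin{corollary}
For every $n\ge1$, $\ S_n^{-108}\le\epsilon_n\le S_n^{-1}$.
\end{corollary}

\begin{proof}
We have $10^{16}\ell(1)<2^{54}$ and $S_n\ge2^{2^{n-1}}$, so $\varepsilon(n,1)\ge S_n^{-108}$. The upper bound is Proposition~\ref{prop:sharp}.
\end{proof}

Theorem~\ref{theo:structure} gives gaps below irrational numbers as well. For $\gamma\in(0,1]$ and $B\ge1$, let $\Delta(B)>0$ be the distance from $\gamma$ to the largest rational $\rho<\gamma$ with $\varphi(\den\rho)\le B$. Define
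$$\eta_0=\frac\gamma2,\qquad\eta_j=\min\Big\{\frac{\eta_{j-1}}{M_j},\ \frac1{11j}\,\Delta\Big(\frac{M_j}{\eta_0\cdots\eta_{j-1}}\Big)\Big\}.$$

\begin{corollary}\label{cor:acc}
No ideal of germs in $\C^n$ has its threshold in the interval $(\gamma-\eta_n,\gamma)$.
\end{corollary}

\begin{proof}
By (\ref{eq:general}) it suffices to consider $c=lc(f)$. If $0<\gamma-c<\eta_n$, then $\delta_0\ge\eta_0$. Suppose that $\delta_i\ge\eta_i$ for $i<j$. In case (A) we get $\delta_j\ge\eta_j$ at once. In case (B) we have $\gamma-c+10j\delta_j\ge11j\eta_j$, and again $\delta_j\ge\eta_j$. This contradicts $\delta_{n'}=0$.
\end{proof}

Since $lc(\cI^n)=lc(\cI)/n\le1$, this is an effective form of the ascending chain condition of \cite{dFEM} on manifolds. We conclude with two more consequences of Theorem~\ref{theo:main}.

\begin{corollary}\label{cor:jet}
Let $f,g\in\mi$ be nonzero, and let $f-g\in\mi^N$ with $N>n/(p\,\varepsilon(n,q))$. Then $lc(f)\ge p/q$ if and only if $lc(g)\ge p/q$. In particular, log canonicity of a hypersurface in $\C^n$ is decided by the Taylor polynomial of degree $nS_n^{108}$ of its equation.
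\end{corollary}

\begin{proof}
By \cite[Thm.~2.9]{DK} and Skoda's inequality, $|lc(f)-lc(g)|\le n/N$. So if one of the two thresholds is less than $p/q$, Theorem~\ref{theo:main} shows that the other one is too.
\end{proof}

\begin{corollary}
Let $X$ be a normal, log canonical, local complete intersection variety of dimension $n$. If the threshold $c$ of a nonzero ideal at a point of $X$ satisfies $0<c<p/q$, then $c\le p/q-p\,\varepsilon(2n,q)$.
\end{corollary}

\begin{proof}
Near the point, $X$ embeds in a smooth variety of dimension $N\le2n$, see \cite{dFEM}. Let $\fb$ be the ideal of $X$, and let $\fa$ be the preimage of the given ideal. By inversion of adjunction \cite{EM}, the pair defined by $\fb^{N-n}\fa^t$ is log canonical exactly for $t\le c$. Hence $\cI=\fb^{q(N-n)}\fa^p$ satisfies $c/p\le lc(\cI)<1/q$, and Theorem~\ref{theo:main} applies.
\end{proof}

{\it Remarks.} 1. The doubly exponential degree in Corollary~\ref{cor:jet} is necessary. The function
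$$z_1^{S_0+1}+\ldots+z_{n-1}^{S_{n-2}+1}+z_n^{S_{n-1}}$$
has threshold $1$, and its threshold drops when the last term is removed.

\medskip

2. The factor $\log\log16q$ in (\ref{eq:main}) comes only from the passage from $\varphi(\den\rho)$ to $\den\rho$. We do not know whether it can be removed.

\end{document}
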